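\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\one}{\mathbf 1}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\HF}{\operatorname{HF}}
\newcommand{\semb}{\hookrightarrow_{s}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Local rigidity of symplectic embeddings\\ between convex toric domains}
\author{Claude}
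\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study symplectic embeddings between nearby convex toric domains in
every dimension. Fix a moment region with $C^1$ strictly convex outer
boundary, and a compact subset of the open orthant. We prove that an
embedding between sufficiently close perturbations forces an inclusion
of their moment regions on that compact set, up to a symmetry. This
remains true after stabilization, and the compact set cannot be omitted.
We also prove that domains of this class are determined by their
generalized capacities. The obstruction is a family of integer
polynomials which count Floer half-cylinders with boundary on torus
fibers. Products of orbit multiplicities identify these polynomials at
the diagonal of the moment region, and the pair-of-pants product carries
this information along the boundary.
\end{abstract}

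\tableofcontents

\section{Introduction}

An inclusion of moment regions gives a symplectic embedding of toric
domains. A basic problem in quantitative symplectic geometry is to decide
when the converse holds. Gromov's non-squeezing theorem is the first
positive answer. For domains of very different shapes the converse fails
badly, as shown by Guth \cite{Guth} and Cristofaro-Gardiner \cite{CG}.

Positive answers are known for particular families. In dimension four
they come from holomorphic foliations \cite{HL}, from embedded contact
homology \cite{Hut16,MST}, and from Lagrangian tori. By the last method,
Hind--Kerman \cite{HK} and Hind--Zhang \cite{HZ21,HZ26} obtain sharp
criteria for ellipsoid targets, and for torus fibers whose smaller area
is at least half the capacity of a cylinder containing the target.
Less is known in higher dimensions. Gutt and Hutchings \cite{GH} settle
the case in which the source is a cube, and Siegel \cite{Siegel} and
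Michala \cite{Michala} obtain sharp stabilized obstructions for certain
polydisks. The filtered equivariant homology of toric domains is modelled
in \cite{Siegel,LZ}.

Our starting point is the recent work of Deutsch \cite{Deutsch}. It shows
that products of orbit covering multiplicities, which rational capacities
discard, can obstruct embeddings, and it uses them to prove that
inclusion is optimal for one explicit pair of domains, even after
stabilization. We combine these multiplicities with the product in Floer
homology. This gives sharp obstructions near every strictly convex moment
region with $C^1$ outer boundary.

Let $n\geq2$ and $\mu(z)=\pi(|z_1|^2,\ldots,|z_n|^2)$. A \emph{moment
region} is a compact convex set $\Omega\subset\R^n_{\geq0}$ with nonempty
interior which is closed under decreasing coordinates. Thus
$X_\Omega=\mu^{-1}(\Omega)$ is a convex toric domain in the sense of
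\cite{GH}. Put
\[
 \Omega_+=\Omega\cap\R^n_{>0},\qquad
 \partial_+\Omega=\partial\Omega\cap\R^n_{>0}.
\]
We call $\Omega$ \emph{regular} if $\partial_+\Omega$ is $C^1$ and
contains no line segment. We call $\Omega$ \emph{$\varepsilon$-close} to
$\Omega_0$ if
$(1-\varepsilon)\Omega_0\subset\Omega\subset(1+\varepsilon)\Omega_0$.
Write $X_\Omega\semb X_{\Omega'}$ if, for some $N\geq0$, there is a
symplectic embedding
\[
 \operatorname{int}(X_\Omega)\times\C^N\hookrightarrow X_{\Omega'}\times\C^N .
\]
The letter $\sigma$ always denotes a permutation of the coordinates.

\begin{theorem}[Local rigidity]\label{thm:local}
Let $\Omega_0$ be a regular moment region and let $K\subset\R^n_{>0}$ be
compact. There is $\varepsilon>0$ with the following property. If
$\Omega$ and $\Omega'$ are moment regions $\varepsilon$-close to
$\Omega_0$ and $X_\Omega\semb X_{\Omega'}$, then
\[
 \sigma\Omega\cap K\subset\Omega'
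\]
for some $\sigma$ with $\sigma\Omega_0=\Omega_0$.
\end{theorem}

The regions $\Omega$ and $\Omega'$ need not be regular, and $\varepsilon$
does not depend on $N$. For compactly supported perturbations the theorem
immediately solves the embedding problem.

\begin{corollary}\label{cor:iff}
In Theorem~\ref{thm:local}, take $K$ invariant under permutations, and
suppose that $\Omega$ and $\Omega'$ are $\varepsilon$-close to $\Omega_0$
and agree with it outside $K$. For every $N\geq0$, there is a symplectic
embedding
$\operatorname{int}(X_\Omega)\times\C^N\hookrightarrow X_{\Omega'}\times\C^N$
if and only if $\sigma\Omega\subset\Omega'$ for some $\sigma$.
\end{corollary}

If $\partial_+\Omega_0$ has positive curvature, this applies to all
$C^2$-small perturbations of the boundary supported in $K$. We know of no
earlier result of this kind for a general strictly convex region, even
when $n=2$ and $N=0$. The obstruction does not follow from volume, the
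rational Gutt--Hutchings capacities or the ECH capacities; see
Remark~\ref{rem:capacities}.

The restriction to a compact set reflects actual flexibility near the
coordinate hyperplanes.

\begin{proposition}\label{prop:flexible}
Let $n\geq3$ and
$\Omega_0=\{x\in\R^n_{\geq0}\mid\sum_i(x_i+x_i^2)\leq1\}$. For every
$\varepsilon>0$ there is a moment region $\Omega'$, $\varepsilon$-close to
$\Omega_0$, such that $X_{\Omega_0}$ embeds symplectically into
$X_{\Omega'}$ although $\Omega_0\not\subset\Omega'$.
\end{proposition}

When embeddings exist in both directions, neither closeness nor a compact
set is needed.

\begin{theorem}[Recognition]\label{thm:recognition}
Let $\Omega$ and $\Omega'$ be regular. If
$X_\Omega\semb X_{\lambda\Omega'}$ and $X_{\Omega'}\semb X_{\lambda\Omega}$
for every $\lambda>1$, then $\Omega'=\sigma\Omega$ for some $\sigma$.
\end{theorem}

The hypothesis holds if the two domains have the same generalized
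capacities, since these include the embedding capacities. The theorem
therefore answers the recognition question of Cieliebak, Hofer, Latschev
and Schlenk \cite[Section~3.6, Question~2]{CHLS} for regular convex toric
domains. The closest earlier result is due to Hutchings \cite{Hut24}, who
shows that generic convex or concave toric domains in $\R^4$ are
determined by the symplectomorphism types of their interiors.

Our proof of Theorem~\ref{thm:local} uses compactness and gives no value
for $\varepsilon$. Near a cube the same method gives explicit constants,
with no regularity assumption.

\begin{theorem}\label{thm:cube}
Suppose that $[0,1]^n\subset\Omega$, that $\Omega'\subset[0,c]^n$, and
that $X_\Omega\semb X_{\Omega'}$.
\begin{enumerate}
\item[(a)] If $c<3/2$ and $X_{\Omega'}$ is a polydisk, then
$\sigma\Omega\subset\Omega'$ for some $\sigma$.
\item[(b)] If $c<1+1/n$, then
$\sigma\Omega\cap[1,\infty)^n\subset\Omega'$ for some $\sigma$.
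\end{enumerate}
\end{theorem}

The constant in (a) cannot be increased. The ellipsoid $E(3/2,3)$ contains
the polydisk $P(1,1)$ and embeds into $P(c,c)$ for every $c>3/2$
\cite{FM}, and one can multiply this example by unit disks. For $n=2$,
the theorem overlaps with \cite{Hut16,Siegel,HK,HZ26}.

We now describe the obstruction behind these results. Let $h$ and $h'$ be
the support functions of $\Omega$ and $\Omega'$. With
$\N=\{0,1,2,\ldots\}$ and $\one=(1,\ldots,1)$, put
\[
 |v|=\sum_iv_i,\qquad v!=\prod_iv_i!,\qquad
 m(x)=\min_ix_i,\qquad \delta(\Omega)=\max_{\Omega}m .
\]
The point $\delta(\Omega)\one$ lies on $\partial_+\Omega$; we call it the
\emph{diagonal point}. Define a linear functional $\Pi$ on polynomials in
$s_1,\ldots,s_n$ by $\Pi(s^u)=1/u!$.

\begin{definition}\label{def:system}
A \emph{system} from $\Omega$ to $\Omega'$ is a family of polynomials
$f_v$, $v\in\N^n$, over a field of characteristic zero. Each $f_v$ is zero
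or homogeneous of degree $|v|$, and the following conditions hold.
\begin{enumerate}
\item[(S1)] If $s^u$ occurs in $f_v$, then $h(u)\leq h'(v)$.
\item[(S2)] If $\ip ux+m(x)>h'(v)+h'(w)$ for some $x\in\Omega_+$, then
$s^u$ has the same coefficient in $f_vf_w$ and in $f_{v+w}$.
\item[(S3)] If $h'(v)<(|v|+1)\,\delta(\Omega)$, then $\Pi(f_v)=1/v!$.
\end{enumerate}
\end{definition}

An inclusion $\Omega\subset\Omega'$ gives the system $f_v=s^v$.

\begin{theorem}\label{thm:system}
If $X_\Omega\semb X_{\Omega'}$, then for every $0<r<1$ there is a system
from $r\Omega$ to $\Omega'$ with integer coefficients.
\end{theorem}

The vector $v$ specifies a circle action on the target. The polynomial
$f_v$ counts Floer half-cylinders for this action with boundary on the
image of a fiber $\mu^{-1}(x)$, and $u$ records the boundary class.
Condition (S1) is positivity of energy. Condition (S2) is multiplicativity
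of the closed--open map below the least area $m(x)$ of a holomorphic disk.
The factorials in (S3) are the Euler numbers which produce the torsion in
\cite{Deutsch}.

The ingredients of this construction have precedents. Half-cylinder counts
appear in \cite{Albers,BC,TV}, and Floer theory below the least disk area
is due to Chekanov \cite{Chekanov}. The classes attached to circle actions
are versions of the Seidel elements \cite{Seidel,AS}. Moving the fiber to
constrain disk classes is used in \cite{STV,HZ21}, and (S3) is an analogue
of Tonkonog's period formula \cite{Tonkonog}. Siegel \cite{Siegel} obtains
nonlinear obstructions from a different structure, the $L_\infty$
operations of symplectic field theory. All our moduli spaces are regular
for generic almost complex structures, so no virtual techniques are needed.

To deduce rigidity, we first consider the limiting case of two regular
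regions with the same diagonal point. There (S2) and smoothness force
$f_v$ to be a monomial for $v$ near the normal ray. The factorials in (S3)
show that this monomial is $s^{\sigma v}$. We then use (S2) to continue
this conclusion along the boundary. Finitely many polynomials control all
nearby normal directions, so the resulting inequalities survive a
perturbation of the regions.

\paragraph{Organization of the paper.}
Section~\ref{sec:systems} gives the elementary properties of systems and
proves Theorem~\ref{thm:cube}. Section~\ref{sec:regular} proves
Theorems~\ref{thm:local} and~\ref{thm:recognition} and
Proposition~\ref{prop:flexible}. These two sections assume
Theorem~\ref{thm:system}, whose proof occupies the rest of the paper.
We construct the polynomials in Section~\ref{sec:counts}, establish (S3)
in Section~\ref{sec:multiplicity}, and treat the additional factors in
Section~\ref{sec:stabilization}.

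\paragraph{Use of AI.}
This paper was written by an AI model. Its proofs have not been checked
by a human reader or by a proof assistant.

\section{Systems of polynomials}\label{sec:systems}

Condition (S2) is only a truncated product formula. It is nevertheless
enough to control leading terms, and near a cube this already gives sharp
obstructions.

\subsection{Leading terms and limits}

For $x\in\R^n_{>0}$, give $s^u$ the weight $\ip ux$. For a nonzero
polynomial $f$, let $\deg_xf$ be the largest weight of its terms, and let
$\ini_xf$ be the sum of the terms of that weight. Then
$\ini_x(fg)=\ini_xf\cdot\ini_xg$.

Fix a system from $\Omega$ to $\Omega'$ and put
\[
 E_x(v)=h'(v)-\ip vx,\qquad v\in\R^n .
\]
This function is subadditive and positively homogeneous. The point $x$
lies in $\Omega'$ exactly when $E_x\geq0$ on $\R^n_{\geq0}$. Call
$v\in\N^n$ \emph{standard at $x$} if $\ini_xf_v=s^v$.

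\begin{lemma}\label{lem:leading}
Let $x\in\Omega_+$.
\begin{enumerate}
\item[(a)] If $v$ is standard at $x$, then $E_x(v)\geq0$.
\item[(b)] If $E_x(v)+E_x(w)<m(x)$, then $f_vf_w$ and $f_{v+w}$ have the
same terms of weight at least $\ip{v+w}x$. In particular, if two of $v$,
$w$, $v+w$ are standard at $x$, then so is the third.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a), condition (S1) gives $\ip vx\leq h(v)\leq h'(v)$. In (b), every
$u$ with $\ip ux\geq\ip{v+w}x$ satisfies the hypothesis of (S2).
\end{proof}

Replacing each $s^u$ by $s^{\sigma u}$ turns a system $f$ from $\Omega$ to
$\Omega'$ into a system $\sigma f$ from $\sigma\Omega$ to $\Omega'$.

We also need to take limits of systems. Fix a nonprincipal ultrafilter on
$\N$, and say that a statement holds for \emph{most} $j$ if it holds on a
member of the ultrafilter. The corresponding ultrapower of $\Q$ is a field
of characteristic zero.

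\begin{lemma}\label{lem:limit}
Let $\Omega_j\to\Omega$ and $\Omega_j'\to\Omega'$ be moment regions
converging in the Hausdorff metric, and let $f^j$ be integer systems from
$\Omega_j$ to $\Omega'_j$. The sequences of coefficients define a system
$f$ from $\Omega$ to $\Omega'$ over the ultrapower of $\Q$. For each $v$
and most $j$, the polynomials $f_v$ and $f_v^j$ have the same monomials,
and the same monomials with coefficient one.
\end{lemma}

\begin{proof}
There are finitely many monomials of degree $|v|$, which gives the last
assertion. The inequality in (S1) passes to the limit. The hypotheses of
(S2) and (S3) are strict inequalities. If they hold in the limit, then
they hold for all large $j$, and the resulting identities hold in the
ultrapower.
\end{proof}

\subsection{Regions near a cube}

\begin{proof}[Proof of Theorem~\ref{thm:cube}]
In both cases $c<3/2$. Take $r<1$ with $2c<3r$, and an integer system from
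$r\Omega$ to $\Omega'$. Let $e_i$ be the coordinate vectors and write
$f_{e_i}=\sum_lc_{il}s_l$. Condition (S2) at $x=r\one$ gives
$f_{e_i}f_{e_j}=f_{e_i+e_j}$, and (S3) applies to $e_i$ and $e_i+e_j$.
The former gives $\sum_lc_{il}=1$. The latter gives
\[
 1-\frac12\sum_lc_{il}c_{jl}=\Pi(f_{e_i}f_{e_j})
 =\begin{cases}1&i\neq j,\\ 1/2&i=j.\end{cases}
\]
So $(c_{il})$ is an integer orthogonal matrix with row sums one, hence a
permutation matrix. After permuting $\Omega$, we have $f_{e_i}=s_i$. By
(S1), $r\,h(e_i)\leq h'(e_i)$ for all $i$. If $X_{\Omega'}$ is a polydisk,
this says that $r\Omega\subset\Omega'$.

In case (b), take $r$ with $c<r(1+1/n)$, and let $y\in r\Omega$ have all
coordinates at least $r$. Then $0\leq E_y(e_i)\leq c-r<m(y)/n$. Suppose
that $y\notin\Omega'$, so that $E_y(v)<0$ for some $v\in\N^n$. The points
$\lceil tv\rceil$, $0\leq t\leq1$, lie on a path of unit steps from $0$ to
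$v$. Each step has the form $w\mapsto w+e_i$, where $w=tv+\theta$ with
$\theta\in[0,1]^n$ and $\theta_i=0$. Hence
\[
 E_y(w)+E_y(e_i)\leq\sum_lE_y(e_l)<m(y).
\]
By Lemma~\ref{lem:leading}(b) and induction, $v$ is standard at $y$. This
contradicts Lemma~\ref{lem:leading}(a), so $y\in\Omega'$.

Both assertions follow by letting $r\uparrow1$ along a sequence on which
the permutation is constant.
\end{proof}

\section{From cubes to regular regions}\label{sec:regular}

Near a cube, the coordinate vectors have small $E_x$ and generate all
directions. For a regular region their role is taken by long lattice
vectors near a normal ray.

Let $\Omega$ be regular and $x\in\partial_+\Omega$. Write $\nu(x)$ for the
unique outward normal at $x$ with coordinate sum one. It depends
continuously on $x$. Its entries are positive, since otherwise decreasing
a coordinate of $x$ would give a segment in $\partial_+\Omega$. The point
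$x$ is the only maximizer of $\ip{\nu(x)}\cdot$ on $\Omega$, so $h$ is
differentiable at $\nu(x)$ with gradient $x$. We write $\nu'$ for the
normal of a regular region $\Omega'$. By homogeneity, for
$x\in\partial_+\Omega'$ and every $R$,
\begin{equation}\label{eq:small}
 \sup_{\|c\|_\infty\leq R}E_x\bigl(t\nu'(x)+c\bigr)\longrightarrow0
 \qquad(t\to\infty).
\end{equation}

For a vector $\xi\in\R^n_{>0}$, consider the tubes
\[
 T(R,t_0)=\{v\in\Z^n\mid\|v-t\xi\|_\infty\leq R\text{ for some }t\geq t_0\}.
\]
For $R\geq1$ they are connected by unit steps. A statement holds
\emph{along $\xi$} if, for every $R$, it holds on $T(R,t_0)$ for some
$t_0$. A system between regular regions is \emph{anchored at $x$} if
$x\in\partial_+\Omega\cap\partial_+\Omega'$ and, along $\nu'(x)$, all
lattice vectors are standard at $x$.

\subsection{The arithmetic step}

In this subsection $f$ is a system between regular regions $\Omega$ and
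$\Omega'$.

\begin{lemma}\label{lem:monomial}
Let $x\in\partial_+\Omega\cap\partial_+\Omega'$. Suppose that $f_v\neq0$
and $\deg_xf_v=\ip vx$ along $\nu'(x)$. Then there are nonzero scalars
$c_1,\ldots,c_n$ and an integer matrix $A$ with $A\nu'(x)=\nu(x)$ such that
\[
 \ini_xf_v=c^vs^{Av}\qquad\text{along }\nu'(x).
\]
\end{lemma}

\begin{proof}
Put $F_v=\ini_xf_v$ and fix $R\geq1$. By \eqref{eq:small} and
Lemma~\ref{lem:leading}(b), there is $t_0$ such that $F_vF_w=F_{v+w}$ for
all $v,w\in T(2R+1,t_0)$. For $v,w\in T(2R,t_0)$ we obtain
\[
 F_{v+e_i}F_w=F_{v+w+e_i}=F_vF_{w+e_i}.
\]
Thus the rational function $g_i=F_{v+e_i}/F_v$ does not depend on $v$, and
it does not depend on $R$ because any two tubes meet. The quotient
$F_v/g^v$ is constant on $T(2R,t_0)$. The identity $F_{2v}=F_v^2$, for
$v\in T(R,t_0)$, shows that this constant is one. So $F_v=g^v$ along
$\nu'(x)$.

If $s^u$ occurs in $F_v$, then $\ip ux=\ip vx$ and $|u|=|v|$. By (S1),
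\[
 0\leq h(u)-\ip ux\leq E_x(v).
\]
As $v$ tends to infinity in a tube, every limit point of $u/|u|$ is
therefore a normal to $\Omega$ at $x$. This normal is unique, so
\begin{equation}\label{eq:direction}
 u/|u|\longrightarrow\nu(x).
\end{equation}

Fix $j$. Define the \emph{width} of a nonzero polynomial as the difference
between its largest and smallest exponents of $s_j$. Width is additive on
products, so it extends to nonzero rational functions. If
$\omega\in\Z^n$ is the vector of widths of the $g_i$, then $F_v$ has width
$\ip\omega v\geq0$. By \eqref{eq:direction} this width is $o(|v|)$, and
hence $\ip\omega{\nu'(x)}=0$. For large $t$, choose a lattice point $v$
with $\|v-(t\nu'(x)-2\omega)\|_\infty\leq1$. Then
\[
 0\leq\ip\omega v\leq-2\|\omega\|_2^2+\|\omega\|_1,
\]
which forces $\omega=0$. This holds for every $j$, so the $F_v$ are
monomials and the $g_i$ are Laurent monomials. Finally,
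\eqref{eq:direction} gives $A\nu'(x)=\nu(x)$.
\end{proof}

The multiplicities now determine the matrix $A$ at the diagonal point.

\begin{lemma}\label{lem:diagonal}
We have $\delta(\Omega)\leq\delta(\Omega')$. If equality holds, then
$\sigma f$ is anchored at the diagonal point for some $\sigma$.
\end{lemma}

\begin{proof}
Put $\delta=\delta(\Omega)$, $\delta'=\delta(\Omega')$ and $x=\delta'\one$,
and suppose that $\delta\geq\delta'$. By \eqref{eq:small}, the difference
$h'(v)-\delta'|v|$ tends to zero along $\nu'(x)$. Hence (S3) applies there
and $f_v\neq0$. For a monomial $s^u$ of $f_v$, condition (S1) gives
$\delta|v|\leq h(u)\leq h'(v)$. It follows that $\delta=\delta'$.

All terms of $f_v$ now have weight $\ip vx$. By Lemma~\ref{lem:monomial},
$f_v=c^vs^{Av}$ along $\nu'(x)$, and (S3) becomes $(Av)!=c^v\,v!$. Taking
the quotient of the identities for $v+e_i$ and $v$ gives
\[
 \frac{(Av+Ae_i)!}{(Av)!}=c_i(v_i+1).
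\]
Both sides are rational functions of $v$. They agree on arbitrarily large
boxes of lattice points, so they are equal. Let $a_1,\ldots,a_n$ be the
rows of $A$. Comparing the homogeneous parts of top degree gives
\begin{equation}\label{eq:rows}
 \prod_j\ip{a_j}v^{A_{ji}}=c_iv_i\qquad(1\leq i\leq n).
\end{equation}

Every row pairs positively with $\nu'(x)$, since $A\nu'(x)=\nu(x)$. Write
$a_j=k_jp_j$ with $k_j$ a positive integer and $p_j$ primitive. Distinct
vectors among the $p_j$ are not proportional. Let $p$ be one of them and
put $k=\sum_{p_j=p}k_j$. The linear form $\ip pv$ occurs on the left of
\eqref{eq:rows} with exponent $k\ip p{e_i}$. Choose $i$ for which this is
nonzero. Unique factorization gives $p=e_i$ and $k=1$. Thus the rows of
$A$ are distinct coordinate vectors. So $A$ is a permutation matrix and
$c^v=1$, and we take $\sigma=A^{-1}$.
\end{proof}

\subsection{The continuation step}

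We first show that finitely many standard vectors control an open cone of
directions. Let $b\in\Z^n$ have all entries at least $2$, and put
$B=b+[-1,1]^n$. Call $b$ a \emph{base at $y\in\Omega_+$} if every lattice
point of $B$ is standard at $y$ and $E_y<m(y)/3$ on $b+[-2,2]^n$. The next
lemma does not require regularity.

\begin{lemma}\label{lem:base}
Let $b$ be a base at $y$. For every integer $l\geq1$, each lattice point
$v\in lB$ with $E_y(v)<m(y)/3$ is standard at $y$. Moreover, $E_y\geq0$ on
the cone over $B$.
\end{lemma}

\begin{proof}
Put $v^{(i)}=\lfloor iv/l\rfloor$ for $0\leq i\leq l$. Each difference
$v^{(i+1)}-v^{(i)}$ is a lattice point of $B$. For $i\geq1$ we can write
$v^{(i)}=\frac{i-1}{l}v+z$ with $z\in b+[-2,1]^n$, so
$E_y(v^{(i)})<2m(y)/3$. Lemma~\ref{lem:leading}(b) shows inductively that
every $v^{(i)}$, $i\geq1$, is standard at $y$.

If $E_y$ were negative somewhere on $B$, it would be negative at a rational
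point $v/l$. Then $v$ would be standard at $y$, contrary to
Lemma~\ref{lem:leading}(a).
\end{proof}

Suppose that $f$ is anchored at $x$. Take $t$ large and a lattice point $b$
with $\|b-t\nu'(x)\|_\infty\leq1/2$. By \eqref{eq:small}, $b$ is a base at
$x$, and $\nu'(x)$ lies in the interior of the cone over $B$. We call such
a base \emph{centered}.

\begin{lemma}\label{lem:open}
Let $f$ be a system between regular regions which is anchored at $x$. There
is an open neighborhood $U\subset\R^n_{>0}$ of $x$ such that
$\Omega\cap U\subset\Omega'$ and $f$ is anchored at every point of
$U\cap\partial_+\Omega\cap\partial_+\Omega'$.
\end{lemma}

\begin{proof}
Choose a centered base $b$ at $x$. Being a base is an open condition on the
point, so $b$ is a base at all $y\in\Omega_+$ near $x$.

Suppose that $y_j\in\Omega\setminus\Omega'$ and $y_j\to x$. Choose
$\xi_j\in\R^n_{\geq0}$ with $|\xi_j|=1$ and $E_{y_j}(\xi_j)<0$. Every limit
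point $\xi$ of this sequence satisfies $E_x(\xi)\leq0$, and hence equals
$\nu'(x)$. So $\xi_j$ lies in the cone over $B$ for large $j$, contradicting
Lemma~\ref{lem:base}. This proves the inclusion.

If $y\in\partial_+\Omega\cap\partial_+\Omega'$ is near $x$, then
$t'\nu'(y)$ lies in the interior of $B$ for some $t'>0$. Let
$v=t\nu'(y)+O(1)$ be a lattice vector and let $l$ be an integer nearest to
$t/t'$. As $t\to\infty$, we have $v/l\to t'\nu'(y)$ and $E_y(v)\to0$. By
Lemma~\ref{lem:base}, $v$ is standard at $y$ for large $t$.
\end{proof}

\begin{lemma}\label{lem:closed}
For a system between regular regions, the set of anchored points is closed
in $\R^n_{>0}$.
\end{lemma}

\begin{proof}
Let $f$ be anchored at $x_j$, with $x_j\to x\in\R^n_{>0}$. Then
$x\in\partial_+\Omega\cap\partial_+\Omega'$. Fix $v\in\N^n$ with
$E_x(v)<m(x)/2$. For large $j$ the same inequality holds at $x_j$. Since
$f$ is anchored at $x_j$, there is $w$ with $E_{x_j}(w)<m(x_j)/2$ such that
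both $w$ and $v+w$ are standard at $x_j$. By Lemma~\ref{lem:leading}(b),
$v$ is standard at $x_j$.

Letting $j\to\infty$, we find that $\deg_xf_v=\ip vx$ and that $s^v$ occurs
in $f_v$ with coefficient one. This applies to all $v$ along $\nu'(x)$.
Lemma~\ref{lem:monomial} shows that $\ini_xf_v$ is a monomial there, so it
equals $s^v$.
\end{proof}

\begin{proposition}\label{prop:two-sided}
Let $\Omega$ and $\Omega'$ be regular. Let $f$ be a system from $\Omega$ to
$\Omega'$, and suppose that there is also a system from $\Omega'$ to
$\Omega$. Then, for some $\sigma$, we have $\sigma\Omega=\Omega'$ and
$\sigma f$ is anchored at every point of $\partial_+\Omega'$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:diagonal}, the two regions have the same diagonal point
$x_0$. After permuting $\Omega$, we may assume that $f$ is anchored at
$x_0$. The same lemma gives a permutation $\rho$ and a system $g$ from
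$\rho\Omega'$ to $\Omega$ which is anchored at $x_0$. Let $\Gamma$ be the
finite group generated by $\rho$, and let $Z$ be the set of $x$ such that
both $f$ and $g$ are anchored at every point of $\Gamma x$. Then
$x_0\in Z$, and $Z$ is closed in $\partial_+\Omega$ by
Lemma~\ref{lem:closed}.

Let $x\in Z$. Apply Lemma~\ref{lem:open} to both systems at every point of
$\Gamma x$. We obtain a $\Gamma$-invariant open neighborhood $U$ of
$\Gamma x$ on which both conclusions of that lemma hold. In particular,
\[
 \rho(\Omega'\cap U)\subset\Omega\cap U\subset\Omega'\cap U .
\]
Since $\rho$ has finite order, these inclusions are equalities. The
boundaries of $\rho\Omega'$, $\Omega$ and $\Omega'$ therefore coincide in
$U$ and are $\Gamma$-invariant there. The second conclusion of
Lemma~\ref{lem:open} gives $U\cap\partial_+\Omega\subset Z$.

Radial projection identifies $\partial_+\Omega$ with an open simplex, so it
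is connected and $Z=\partial_+\Omega$. Thus
$\partial_+\Omega\subset\partial_+\Omega'$, and $\Omega=\Omega'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:recognition}]
Apply Theorem~\ref{thm:system} and Lemma~\ref{lem:limit}, with $r\uparrow1$
and $\lambda\downarrow1$. This gives systems in both directions between
$\Omega$ and $\Omega'$, and Proposition~\ref{prop:two-sided} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Suppose that the theorem fails for $\varepsilon=1/j$, for every $j\geq2$,
and let $\Omega_j$, $\Omega'_j$ be counterexamples. For each symmetry
$\sigma$ of $\Omega_0$, the set $\sigma\Omega_j\cap K$ contains a point
outside the closed set $\Omega'_j$. We can therefore choose
$r_j\in(1-1/j,1)$ so that, for each such $\sigma$, there is a point
\[
 y_{j,\sigma}\in(r_j\sigma\Omega_j\cap r_jK)\setminus\Omega'_j .
\]
Theorem~\ref{thm:system} gives integer systems $f^j$ from $r_j\Omega_j$ to
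$\Omega'_j$. Their limit $f$ is a system from $\Omega_0$ to itself. By
Proposition~\ref{prop:two-sided}, there is a symmetry $\sigma$ of
$\Omega_0$ for which $\sigma f$ is anchored on all of $\partial_+\Omega_0$.

Put $y_j=y_{j,\sigma}$ and let $x$ be the limit of $y_j$ along the
ultrafilter. It lies in $K\cap\partial_+\Omega_0$. Choose a centered base
$b$ at $x$ for $\sigma f$. Only finitely many polynomials are involved, so
by Lemma~\ref{lem:limit}, $b$ is a base at $y_j$ for $\sigma f^j$, for most
$j$. Lemma~\ref{lem:base} then gives $h'_j\geq\ip\cdot{y_j}$ on the cone
over $B$, where $h'_j$ is the support function of $\Omega'_j$.

On the other hand, $y_j\notin\Omega'_j$, so $h'_j(\xi_j)<\ip{\xi_j}{y_j}$
for some $\xi_j\in\R^n_{\geq0}$ with $|\xi_j|=1$. The limit of $\xi_j$
along the ultrafilter is the normal to $\Omega_0$ at $x$. Hence $\xi_j$
lies in the cone over $B$ for most $j$, a contradiction.
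\end{proof}

\begin{remark}\label{rem:capacities}
Choose $x\in\partial_+\Omega_0$ off the diagonal, with normal not
proportional to an integer vector. Let $K$ be a compact neighborhood of the
permutations of $x$, let $\varepsilon$ be given by
Theorem~\ref{thm:local}, and let $\Omega$ be the convex hull of
$(1-\varepsilon/2)\Omega_0$ and $\prod_i[0,x_i]$. The support function of
$\Omega$ is strictly smaller than that of $\Omega_0$ at every nonzero
$v\in\N^n$. Its volume and its value of $\delta$ are also smaller.

The rational Gutt--Hutchings capacities are $c_k=\min_{|v|=k}h(v)$
\cite[Theorem~1.6]{GH}, so $c_k/k\to\delta$. Hence
$\sup_kc_k(X_\Omega)/c_k(X_{\Omega_0})<1$. For $n=2$ the same holds for the
ECH capacities, by their lattice path formula
\cite[Proposition~5.6]{Hut16} and their volume asymptotics \cite{CGHR}.
For $\lambda>1$ close to one, none of these invariants obstructs an
embedding of $X_{\lambda\Omega}$ into $X_{\Omega_0}$.
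Theorem~\ref{thm:local} excludes it, even after stabilization.
\end{remark}

\subsection*{The role of the compact set}

The threshold $m(x)$ in (S2) vanishes on the coordinate hyperplanes. There
a small cap can be pushed aside inside reduced disks, as in McDuff's method
of probes \cite{McDuff}.

\begin{proof}[Proof of Proposition~\ref{prop:flexible}]
Choose a point $x_*=(y_*,0)$ with $y_*\in\R^{n-1}_{>0}$ on the sphere
$\sum_i(x_i+x_i^2)=1$. Its normal is $(\xi,1)$, where $\xi=\one+2y_*$, and
$x_*$ is the only maximizer of $\ip{(\xi,1)}\cdot$ on $\Omega_0$. Since
$n\geq3$, we may assume that $\xi_1/\xi_2$ is irrational. There is then
$k\in\Z^{n-1}$ such that $\gamma=1+\ip\xi k$ lies in $(0,1/2)$. Put
\[
 y=(x_1,\ldots,x_{n-1})-x_nk,\qquad t=\ip\xi{y_*-y}.
\]
On $\Omega_0$ the supporting inequality at $x_*$ reads $\gamma x_n\leq t$.
For small $\eta>0$, define
\[
 \Omega'=(1+\varepsilon)\Omega_0\cap
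 \{\ip{(\xi,1-2\gamma)}x\leq\ip\xi{y_*}-\eta\}.
\]
This is a moment region which is $\varepsilon$-close to $\Omega_0$. Its
last defining inequality reads $t+\gamma x_n\geq\eta$, so
$x_*\notin\Omega'$.

Where $z_1,\ldots,z_{n-1}$ are nonzero, let $\theta\in(\R/\Z)^{n-1}$ be
their angles and put $\zeta=z_ne^{2\pi i\ip k\theta}$. Then
$(y,\theta,\zeta)$ are Darboux coordinates and $\pi|\zeta|^2=x_n$. Put
$\varrho=\sqrt{\eta/(\pi\gamma)}$, and choose a smooth function
$\chi\colon\R\to[0,2\varrho]$ equal to $2\varrho$ for $t\leq\eta$ and to
$0$ for $t\geq2\eta$. The time-one map of the Hamiltonian
$-\chi(t)\operatorname{Im}\zeta$ preserves $y$ and translates $\zeta$ by
$\chi(t)$.

As $\eta\to0$, the set $\Omega_0\cap\{t\leq3\eta\}$ shrinks to $x_*$. For
small $\eta$, the flow is therefore defined on the corresponding part of
$X_{\Omega_0}$ and keeps it inside $X_{(1+\varepsilon)\Omega_0}$. Extend
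the time-one map by the identity. Since it preserves $t$, the result is a
symplectic embedding. A point of $X_{\Omega_0}$ with $t\leq\eta$ has
$t\geq0$ and $|\zeta|\leq\varrho$, so its image has $|\zeta|\geq\varrho$,
that is, $\gamma x_n\geq\eta$. Thus $t+\gamma x_n\geq\eta$ on the whole
image.
\end{proof}

\section{Half-cylinders with boundary on torus fibers}\label{sec:counts}

We now construct the polynomials. Throughout this section and the next,
$\Omega\subset\R^d_{\geq0}$ is a moment region and $\phi$ is a compactly
supported Hamiltonian diffeomorphism of $\C^d$. For $a\in\R^d$, put
\[
 Q_a=\ip a\mu,\qquad H_a=Q_a\circ\phi,\qquad \eta(a)=\max_{X_\Omega}H_a .
\]
The function $\eta$ is continuous and subadditive.

\begin{proposition}\label{prop:floer}
There are integer polynomials $f_v$, $v\in\N^d$, satisfying
Definition~\ref{def:system} with $\eta$ in place of $h'$.
\end{proposition}

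\subsection{Conventions}

Let $\lambda_0$ be the standard primitive of the symplectic form $\omega_0$,
and let $J_0$ be the standard complex structure. We take
$X_H=J_0\nabla H$, and the action of a loop $\gamma$ is
$\int\gamma^*\lambda_0-\int H(\gamma)\,dt$. On a cylinder with coordinates
$(\tau,t)$, Floer's equation is
$\partial_\tau\psi+J(\partial_t\psi-X_H)=0$. Inputs lie at $\tau=+\infty$.
If $H\leq H'$, there is a continuation map from the Floer complex of $H$ to
that of $H'$ which does not increase action.

If no entry of $a$ is an integer, the only one-periodic orbit of $H_a$ is
the point $p=\phi^{-1}(0)$. It is non-degenerate and has action zero. We
normalize the Conley--Zehnder grading so that its degree is
$2\sum_j\lfloor a_j\rfloor$. Under $\phi$, its orientation line is the
determinant line of a complex linear operator, and we use the complex
orientation.

Every Hamiltonian $H$ below has the following property for some $R$ and some
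slope $a$: on $\{|z_j|>R\}$, the function $H-a_j\mu_j$ does not depend on
$z_j$. Almost complex structures are compatible with $\omega_0$, may depend
on the point of the domain, and equal $J_0$ outside
$\{\max_j|z_j|\leq R\}$. Where $|\psi_j|>R$, the component $\psi_j$ of a
solution satisfies a linear equation, and
$\Delta\log|\psi_j|=-2\pi\,\partial_\tau a_j\geq0$. For the flat connections
used below, $\log|\psi_j|$ is harmonic there. Thus all solutions remain in
a compact set. There are no holomorphic spheres.

For $x\in\R^d_{>0}$, put $L_x=\mu^{-1}(x)$ and identify $H_1(L_x)$ with
$\Z^d$. The class $u$ has area $\ip ux$ and Maslov index $2|u|$. The
components of a $J_0$-holomorphic disk with boundary on $L_x$ are multiples
of Blaschke products, so a nonconstant disk has area at least $m(x)$. We
always take $J=J_0$ at boundary points of the domain. Consequently,
\begin{equation}\label{eq:no-bubbles}
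 \text{no bubbling occurs if the energy is bounded by a constant less than }m(x).
\end{equation}

In this range we use the usual transversality, compactness and gluing
theorems for Floer's equation, as in the construction of closed--open maps
\cite{FHS,Albers,BC,TV}. A generic $J$ makes every solution of positive
energy regular. Moduli spaces are oriented by the orientation lines of the
orbits \cite{FH} and a fixed spin structure on the torus
\cite[Chapter~8]{FOOO}.

\subsection{The counts}

Fix $v\in\N^d$ and put $a=v+\epsilon\one$ with $\epsilon>0$ small. Let
$\alpha$ be a closed one-form on $[0,\infty)\times\R/\Z$ which equals $dt$
for large $\tau$ and restricts to a nonnegative multiple of $dt$ on the
boundary. Fix $x\in\Omega_+$ and $q\in L_x\setminus\{p\}$. For $u\in\Z^d$,
consider the solutions of
\[
 (d\psi-X_{H_a}\otimes\alpha)^{0,1}=0
\]
which converge to $p$, send $(0,0)$ to $q$, and send the boundary to a loop
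in $L_x$ of class $u$. The expected dimension of this moduli space is
$2(|v|-|u|)$. By Stokes' theorem, the energy of a solution is
\begin{equation}\label{eq:energy}
 \int_{\tau=0}H_a(\psi)\,\alpha-\ip ux\ \leq\ \eta(a)-\ip ux .
\end{equation}
A solution of energy zero would be constant at $p$, which is excluded by
the choice of $q$. For $|u|=|v|$, put
\[
 D(v,u)=\{x\in\Omega_+\mid\ip ux+m(x)>\eta(v)\}.
\]

\begin{lemma}\label{lem:count}
For $x\in D(v,u)$, small $\epsilon$ and generic $J$, the moduli space is
finite. Its signed count $\widetilde n(v,u)$ depends neither on $x$ nor on
the other choices. If $\widetilde n(v,u)\neq0$, then $u\in\N^d$ and
$h(u)\leq\eta(v)$.
\end{lemma}

\begin{proof}
By \eqref{eq:no-bubbles} and \eqref{eq:energy}, there is no bubbling. There
is no breaking either, since $p$ is the only orbit and a Floer cylinder
from $p$ to itself has energy zero. This proves finiteness. The function
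$m$ is concave, so $D(v,u)$ is convex. The permitted forms $\alpha$ also
form a convex set. Any two choices are therefore joined by a path along
which the same compactness argument applies, and the counts agree.

Suppose that the count is nonzero. A point $y\in\Omega_+$ with
$\ip uy>\eta(v)$ would lie in $D(v,u)$, and by \eqref{eq:energy} its moduli
space would be empty for small $\epsilon$. Hence $h(u)\leq\eta(v)$. If
$u_j<0$, take $x\in D(v,u)$ and decrease its $j$-th coordinate to zero.
This increases $\ip ux$ by at least $x_j\geq m(x)$, which gives
$h(u)>\eta(v)$, a contradiction.
\end{proof}

Consider the case $\phi=\mathrm{id}$ and $\Omega=\prod_j[0,x_j]$, with
$J=J_0$ and $\alpha=dt$. In the coordinate $z=e^{-2\pi(\tau+it)}$, the
solutions are
\[
 \psi_j=e^{-2\pi a_j\tau}z^{-v_j}B_j(z),
\]
where $B_j$ is a multiple of a Blaschke product of degree $v_j-u_j$. If
$|u|=|v|$ and $u\neq v$, there are none. If $u=v$, there is exactly one. It
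is regular, because its linearization splits into rank-one problems of
Maslov index zero. Let $\varsigma(u)=\pm1$ be its sign, which does not
depend on $x$.

For general $\phi$, define $n(v,u)=\varsigma(u)\,\widetilde n(v,u)$ for
$u\in\N^d$, with $n(v,u)=0$ if $D(v,u)$ is empty. Put
\[
 f_v=\sum_{u\in\N^d,\ |u|=|v|}n(v,u)\,s^u .
\]
Lemma~\ref{lem:count} gives (S1).

\subsection{The product formula}

\begin{lemma}\label{lem:product}
The polynomials $f_v$ satisfy \textup{(S2)}.
\end{lemma}

\begin{proof}
Let $u\in\N^d$ and $x\in\Omega_+$ satisfy $|u|=|v+w|$ and
$\ip ux+m(x)>\eta(v)+\eta(w)$. Put $a=v+\epsilon\one$ and
$a'=w+\epsilon\one$.

Consider a disk with two interior punctures and one boundary marked point,
and a path of such domains with the following limits. At one end the
punctures collide, leaving a half-cylinder with a pair of pants attached.
At the other end they move to distinct unmarked boundary points, leaving a
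central marked disk with two half-cylinders attached at boundary nodes.

On these domains choose closed one-forms $\alpha$ and $\alpha'$ which are
nonnegative on the boundary, in the same sense as before. Near the first
puncture we require $\alpha=dt$ and $\alpha'=0$, and near the second
puncture the reverse. These conditions are convex, so the forms can be
chosen compatibly with the two limits. In the first limit, we take
$\alpha=\alpha'$ on the half-cylinder, with both equal to $dt$ at the
joining end. In the second, each form lives on its own half-cylinder and
vanishes near the nodes, and $J=J_0$ on the central disk.

Count solutions of
\[
 (d\psi-X_{H_a}\otimes\alpha-X_{H_{a'}}\otimes\alpha')^{0,1}=0
\]
which converge to $p$ at both punctures, have boundary class $u$ on $L_x$,
and send the marked point to $q$. The Hamiltonians Poisson commute and the
forms are closed, so the connection is flat. As in \eqref{eq:energy}, the
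energy is at most
\[
 \eta(a)+\eta(a')-\ip ux<m(x)
\]
for small $\epsilon$. The solutions over the path form an oriented
one-manifold. Since there is no bubbling and no nonconstant Floer cylinder,
its ends lie over the two limits.

In the first limit, the pair of pants has all three asymptotics at $p$. It
has energy zero and is constant. Its linearized operator has index zero,
and it is injective for every $J$ by the energy identity for the linearized
equation. For $J=\phi^*J_0$ the operator is complex linear. So this
solution is regular and counts $+1$, and the first limit contributes
$\widetilde n(v+w,u)$.

In the second limit, the central disk is $J_0$-holomorphic of area less
than $m(x)$, and hence is constant at $q$. Both half-cylinders pass through
$q$. Their classes satisfy $u'+u''=u$, and regularity gives $|u'|\leq|v|$
and $|u''|\leq|w|$, so equality holds in both. Each has nonnegative energy,
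so for small $\epsilon$ we have $x\in D(v,u')$ and $x\in D(w,u'')$.
Conversely, if $n(v,u')n(w,u'')\neq0$ and $u'+u''=u$, then (S1) shows that
$x$ lies in both of these sets. Gluing therefore gives
\[
 \widetilde n(v+w,u)=c\sum_{u'+u''=u}\widetilde n(v,u')\,\widetilde n(w,u'').
\]
Here $c=\pm1$ is the sign of gluing at the boundary nodes. All Maslov
indices are even, so it depends only on $d$. Applying the identity to
$\phi=\mathrm{id}$ gives
$\varsigma(u'+u'')=c\,\varsigma(u')\varsigma(u'')$. Hence $c$ disappears
when $\widetilde n$ is replaced by $n$.
\end{proof}

\section{The multiplicity formula}\label{sec:multiplicity}

It remains to prove (S3). Put $\delta=\delta(\Omega)$ and fix $v\in\N^d$
with $|v|=k$ and $\eta(v)<(k+1)\delta$. We identify $f_v$ with a class in
the Floer homology of the cube $P=\mu^{-1}([0,\delta]^d)\subset X_\Omega$,
and then compute the image of this class in equivariant homology.
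Coefficients in this section are rational.

\subsection{The Floer homology of the cube}

Choose $\ell$ with $\max\{\eta(v),k\delta\}<\ell<(k+1)\delta$. Let $\chi$
be a smooth convex function with $\chi(r)=\epsilon r$ for $r\leq\delta$,
with $\chi''>0$ on $(\delta,\delta+\kappa)$, and with constant non-integer
slope $A>k+1$ beyond this interval. Put
\[
 G=\ell+\sum_j\chi(\mu_j),\qquad a=v+\epsilon\one,\qquad
 c_\epsilon=\max|H_{\epsilon\one}-Q_{\epsilon\one}|=O(\epsilon).
\]
For small $\kappa$ and $\epsilon$, the functions $H_a+c_\epsilon$ and
$Q_{u+\epsilon\one}$, where $u\in\N^d$ and $|u|=k$, are less than $\ell$ on
$\{\max_j\mu_j\leq\delta+2\kappa\}$. They grow at most linearly in $\mu$.
For large $A$ we therefore have
\begin{equation}\label{eq:chains}
 Q_{\epsilon\one}\leq H_{\epsilon\one}+c_\epsilon\leq H_a+c_\epsilon<G,
 \qquad
 Q_{\epsilon\one}\leq Q_{u+\epsilon\one}<G .
\end{equation}

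The one-periodic orbits of $G$ form Morse--Bott tori $T_u$, indexed by
$u\in\N^d$ with all $u_j<A$. On $T_u$ we have $z_j=0$ if $u_j=0$, and
$\chi'(\mu_j)=u_j$ otherwise. The action of $T_u$ lies between
$\delta|u|-d\epsilon\delta-\ell$ and $(\delta+\kappa)|u|-\ell$. For small
$\kappa$ and $\epsilon$, it is negative if $|u|\leq k$ and positive
otherwise. The $j$-fold circle of a convex radial Hamiltonian on $\C$
contributes generators in degrees $2j-1$ and $2j$; see \cite{CFHW} and
\cite[Section~8.1]{Zhao}. After a small perturbation by a perfect Morse
function, $T_u$ thus contributes one generator of degree $2|u|$ and none of
higher degree.

Write $\HF_*$ for the Floer homology of $G$ in nonpositive action. We have
shown that
\begin{equation}\label{eq:top}
 \HF_j=0\quad(j>2k),\qquad
 \dim\HF_{2k}\leq\#\{u\in\N^d\mid|u|=k\}.
\end{equation}
Let $\zeta_u\in\HF_{2k}$ be the image under continuation of the generator
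for $Q_{u+\epsilon\one}$. Let $\zeta\in\HF_{2k}$ be the image of the
generator for $H_a+c_\epsilon$.

\begin{lemma}\label{lem:basis}
We have $\zeta=\sum_un(v,u)\,\zeta_u$.
\end{lemma}

\begin{proof}
Take $x=\delta\one$, so that $x\in D(v,u)$ whenever $|u|=k$. For a
generator of degree $2k$ and nonpositive action, count the half-cylinders
for $G$ which are asymptotic to it, have boundary class $u$ on $L_x$, and
pass through $q$. Multiply the count by $\varsigma(u)s^u$ and sum over
$u\in\N^d$ with $|u|=k$. The energy is at most
\[
 \max_{L_x}G-k\delta=\ell+d\epsilon\delta-k\delta<\delta=m(x),
\]
with room for the small perturbation of $G$. No orbit of $G$ lies on $L_x$.
The counts are therefore defined. There are no generators of degree $2k+1$,
so we obtain a linear map $\Theta$ from $\HF_{2k}$ to polynomials of degree
$k$.

Let $H$ be $H_a+c_\epsilon$ or one of the $Q_{u+\epsilon\one}$. Gluing a
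continuation cylinder to a half-cylinder for $G$ gives a half-cylinder for
a nonincreasing family $H_\tau$, equal to $G$ near $\tau=0$ and to $H$ for
large $\tau$. Deform this family to the constant family $H$ through
nonincreasing families bounded above by $G$. The same energy bound holds
throughout, and there is no breaking at the end where the Hamiltonian is
$H$. Hence
\[
 \Theta(\zeta)=f_v,\qquad \Theta(\zeta_u)=s^u .
\]
The classes $\zeta_u$ are thus independent, and by \eqref{eq:top} they form
a basis. So $\Theta$ is injective, and the lemma follows.
\end{proof}

\subsection{The equivariant step}

Let $\HF^{S^1}_*$ be the $S^1$-equivariant Floer homology of $G$ in
nonpositive action. We use the Borel construction of \cite{BO13,BO17}; see
also \cite[Section~5]{GH}. It has filtered continuation maps, compatible
with composition and with the Gysin sequence
\[
 \cdots\longrightarrow\HF_j\xrightarrow{\ \iota\ }\HF^{S^1}_j
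 \xrightarrow{\ U\ }\HF^{S^1}_{j-2}\longrightarrow\HF_{j-1}
 \longrightarrow\cdots .
\]
The equivariant homology of $Q_{\epsilon\one}$ is $H_*(BS^1;\Q)$, with
generators $\beta_j$ of degree $2j$ and $U\beta_j=\beta_{j-1}$. Let
$b_j\in\HF^{S^1}_{2j}$ be the image of $\beta_j$ under continuation.

The next lemma is the familiar inequality $c_{k+1}(P)>\ell$. We prove it in
the present model by the localization argument of \cite{Zhao}.

\begin{lemma}\label{lem:nonzero}
The class $b_k$ is nonzero.
\end{lemma}

\begin{proof}
The origin $T_0$ is the orbit of least action. We have
$G\geq Q_{\epsilon\one}+\ell$, with equality near the origin. Continuation
therefore identifies $H_*(BS^1;\Q)$ with the equivariant homology of the
subcomplex generated by $T_0$.

The quotient complex has a finite filtration by action. Up to degree
shifts, the homology of its graded pieces consists of the equivariant
homologies of the tori $T_u$, $u\neq0$, with coefficients in rank-one local
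systems. Time shift acts on these tori with finite stabilizers, so their
rational equivariant homologies vanish in large degrees. Hence $b_j\neq0$
for large $j$.

By \eqref{eq:top} and the Gysin sequence, $U$ is injective on
$\HF^{S^1}_{2j}$ for $j>k$. Thus $b_k=U^{j-k}b_j\neq0$.
\end{proof}

The factorials enter through the following Floer-theoretic form of the
Euler class calculation in \cite[Proposition~4.2]{Deutsch}.

\begin{lemma}\label{lem:euler}
There is a sign, depending only on $k$, such that
\[
 \pm b_k=u!\,\iota(\zeta_u)=v!\,\iota(\zeta)
 \qquad\text{for all }u\in\N^d\text{ with }|u|=k .
\]
\end{lemma}

\begin{proof}
Consider continuation from $Q_{\epsilon\one}$ to $Q_{u+\epsilon\one}$, using
$J_0$ and a monotone path of slopes. The equation is complex linear and
invariant under time shift. In the $j$-th coordinate, a solution with
Fourier mode $r$ decays at $+\infty$ if $r<\epsilon$, and at $-\infty$ if
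$r>u_j+\epsilon$. The only decaying solution is therefore zero. The
cokernel consists of the modes $1\leq r\leq u_j$, so it is the
representation
\[
 V=\bigoplus_{j=1}^d\bigoplus_{r=1}^{u_j}\C_r ,
\]
where $\C_r$ has weight $r$, up to an overall choice of sign for the
weights.

The coefficient of the generator of degree $2k$ in the image of $\beta_k$
counts solutions of the Borel equation over $\C P^k$. Before perturbation,
these solutions form a copy of $\C P^k$, with obstruction bundle
$S^{2k+1}\times_{S^1}V$. The count is the Euler number of this sum of line
bundles. It is the product $u!$ of the weights, up to a sign depending only
on $k$. Composing along the second chain in \eqref{eq:chains} gives
$\pm b_k=u!\,\iota(\zeta_u)$.

Now use the first chain. Continuation from $Q_{\epsilon\one}$ to
$H_{\epsilon\one}+c_\epsilon$ is an isomorphism over $\Z$, since the slopes
agree. It sends $\beta_k$ to $\beta_k$, as one sees by isotoping $\phi$ to
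the identity. Conjugation by $\phi$ identifies the next continuation map
with the one from $Q_{\epsilon\one}$ to $Q_a$, which was just computed.
Hence $\pm b_k=v!\,\iota(\zeta)$, with the same sign.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:floer}]
Conditions (S1) and (S2) are Lemmas~\ref{lem:count} and~\ref{lem:product}.
Apply $\iota$ to the identity in Lemma~\ref{lem:basis}. By
Lemma~\ref{lem:euler},
\[
 \frac{b_k}{v!}=\sum_u\frac{n(v,u)}{u!}\,b_k .
\]
Since $b_k\neq0$, this is (S3).
\end{proof}

\section{Stabilization}\label{sec:stabilization}

The variables belonging to the additional factors can be discarded once
those factors are large enough.

\begin{proof}[Proof of Theorem~\ref{thm:system}]
Let $\varphi\colon\operatorname{int}(X_\Omega)\times\C^N\hookrightarrow
X_{\Omega'}\times\C^N$ be a symplectic embedding. Put
\[
 d=n+N,\qquad \delta=\delta(r\Omega),\qquad
 \widetilde\Omega=r\Omega\times[0,2\delta]^N .
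\]
Then $\delta(\widetilde\Omega)=\delta$, and $X_{\widetilde\Omega}$ is a
compact convex subset of the source of $\varphi$. By the extension after
restriction principle \cite{EH}, a compactly supported Hamiltonian
diffeomorphism $\phi$ of $\C^d$ agrees with $\varphi$ on this subset. For
$v\in\N^n$ we have $\eta(v,0)\leq h'(v)$. Let $\widetilde f$ be the family
given by Proposition~\ref{prop:floer} for $\widetilde\Omega$ and $\phi$,
and define
\[
 f_v(s_1,\ldots,s_n)=\widetilde f_{(v,0)}(s_1,\ldots,s_n,0,\ldots,0).
\]

Condition (S1) is inherited, because the support function of
$\widetilde\Omega$ at $(u,0)$ is that of $r\Omega$ at $u$. For (S2), let
$x\in(r\Omega)_+$. Since $m(x)\leq\delta$, the point
$(x,\delta,\ldots,\delta)\in\widetilde\Omega_+$ has the same least
coordinate as $x$. Apply (S2) for $\widetilde f$ at this point, and note
that setting variables equal to zero respects products.

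Finally, suppose that $h'(v)<(|v|+1)\delta$. If an exponent
$\widetilde u\in\N^d$ with $|\widetilde u|=|v|$ has a positive entry among
the last $N$ coordinates, then its pairing with the point
$(\delta,\ldots,\delta,2\delta,\ldots,2\delta)\in\widetilde\Omega$ is at
least $(|v|+1)\delta>\eta(v,0)$. By (S1), this exponent does not occur in
$\widetilde f_{(v,0)}$. Hence $f_v=\widetilde f_{(v,0)}$, and
$\Pi(f_v)=1/v!$.
\end{proof}

\end{document}
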